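\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\bH}{\mathbb H}\newcommand{\bK}{\mathbb K}\newcommand{\bT}{\mathbf T}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\ft}{\mathfrak t}\newcommand{\Bi}{\mathbf i}\newcommand{\Bj}{\mathbf j}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}\newcommand{\la}{\lambda}\newcommand{\si}{\sigma}\newcommand{\vp}{\varphi}
\DeclareMathOperator{\HHH}{HHH}\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Hom}{Hom}
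\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\size}{size}\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\st}{st}\DeclareMathOperator{\ex}{ex}\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[HOMFLYPT homology of algebraic links]{HOMFLYPT homology of algebraic links\\ is the homology of Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the triply graded HOMFLYPT homology of the link of a reduced plane curve singularity is the rational homology of the nested Hilbert schemes of the singularity. This is the homological form of the conjecture of Oblomkov, Rasmussen and Shende, for any number of branches and in all three gradings. It follows that their original formula, which uses weight polynomials, holds exactly when these schemes have pure cohomology.

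The main step is a local $P=W$ theorem. We prove it by making the Frobenius of a variety of Stokes data act on the direct image sheaf of a family of compactified Jacobians.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{nested Hilbert schemes} of a reduced complex plane curve singularity $C$, with local ring $(\cO_C,\mathfrak m)$, are the projective schemes of pairs of ideals
\[
C^{[l,l+m]}=\{\cO_C\supset J\supset I\supset\mathfrak mJ\ :\ \dim\cO_C/J=l,\ \dim J/I=m\}.
\]
Oblomkov and Shende conjectured \cite{OS}, and Maulik proved \cite{Mau}, that their Euler characteristics give the HOMFLYPT polynomial of the link of $C$. Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that the same schemes compute the HOMFLYPT homology of Khovanov and Rozansky \cite{KR}. This conjecture appears in two forms:
\begin{itemize}
\item the original one compares link homology with the weight polynomials of the $C^{[l,l+m]}$;
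\item the homological one compares it with their homology groups (see \cite[\S6]{GKS}, \cite[\S10]{HJO}).
\end{itemize}
We prove the second form for every $C$, and deduce a necessary and sufficient condition for the first.

Write $C$ as the zero set of a Weierstrass polynomial $f(z,w)$ of degree $n\ge2$ in $w$. Its roots over a small circle form a braid $\be$, whose closure is the link of $C$. Let $R=\Q[x_1,\dots,x_n]$ with $\deg x_i=1$. Let $F(\be)$ be the Rouquier complex, normalized so that a positive crossing gives the multiplication map $R\otimes_{R^{s_i}}R\to R$, with $R$ in cohomological degree $0$. Write $\HH^m=\operatorname{Ext}^m_{R\otimes R}(R,-)$, and let $\HHH^{m,j,e}(\be)$ be the part of $H^{-j}(\HH^m(F(\be)))$ of internal degree $e$. Up to an overall shift, this is the HOMFLYPT homology of the link \cite{Kho}. Coefficients are rational unless we say otherwise.

\begin{thm}\label{main}
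For every reduced plane curve singularity $C$ and all $j,l,m$,
\[
H_j\big(C^{[l,l+m]}\big)\ \cong\ \HHH^{m,\;j+m(m-1),\;l-m}(\be).
\]
\end{thm}

In the variables of \cite{ORS}, with $\mu$ the Milnor number, the Poincar\'e series of the link homology is therefore
\[
(a/q)^{\mu-1}\sum_{j,l,m}q^{2l}a^{2m}t^{m^2+j}\dim H_j\big(C^{[l,l+m]}\big).
\]

\begin{cor}\label{purity}
The Betti numbers of the schemes $C^{[l,l+m]}$ depend only on the link of $C$. The weight polynomial formula \cite[Conjecture 2]{ORS} holds for $C$ if and only if every $H^j(C^{[l,l+m]})$ is pure of weight $j$.
\end{cor}

We neither assume nor prove this purity, and the same goes for parity of the link homology. Earlier evidence for the triply graded conjecture came from computing the two sides separately. Hilbert schemes for torus knots were treated in \cite{ORS}, and the homology of positive torus links in \cite{HM}. Kivinen and Trinh \cite{KT} proved a variant with Quot schemes for $w^n=z^d$ when $n$ is coprime to or divides $d$. Oblomkov \cite{Obl} recently computed the motivic classes of these Quot schemes for all branches. Our proof computes neither side.

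\subsection{}
Each side of Theorem \ref{main} is governed by a filtration. Webster and Williamson \cite{WW1,WW2} showed that the gradings on HOMFLYPT homology come from weights. For a positive braid this leads to descriptions of the link homology as the weight-graded cohomology of varieties of flags; see Shende--Treumann--Zaslow \cite{STZ}, Galashin--Lam \cite{GL} and Trinh \cite{Tri}. The cohomology of Hilbert schemes is governed by the perverse filtration on a compactified Jacobian, by Maulik--Yun \cite{MY} and Migliorini--Shende \cite{MiS}.

It was proposed in \cite{STZ}, and in a parabolic form in \cite{Tri}, that the two filtrations agree. This is a local analogue of the $P=W$ conjecture \cite{dCHM}, which was proved in \cite{MaS,HMMS}. The underlying spaces were compared for homogeneous singularities in \cite{BBMY}. Maulik, Shen and Yin \cite{MSY} recently proved one prediction of the local conjecture, the existence of a multiplicative splitting of the perverse filtration.

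In Section \ref{sec:var} we choose an integral projective curve $Y_f$ whose only singularity is $C$. We also define a variety $X$ of flags attached to $\be$, and later a torus bundle $X^\sharp$ over it. The diagonal torus $\bar T$ of $\mathrm{PGL}_n$ acts on both.

\begin{thm}\label{PW}
The cohomology ring of the parabolic compactified Jacobian of $Y_f$ is isomorphic to $H^*_{\bar T}(X^\sharp)$, in such a way that $P_i=W_{2i}=W_{2i+1}$ for all $i$.
\end{thm}

\subsection{}
The mechanism is as follows. A sheaf on a curve near $C$ gives a matrix function $\vp(z)$, and hence a differential equation $\hbar z\Psi'=\vp\Psi$. As $\hbar\to0$, the growth of its solutions determines a point of $X$. Conversely, a maximum principle recovers the curve, to any accuracy, from finitely many growth rates.

Growth rates are orders of vanishing along the boundary of an algebraic variety, so the Galois action respects them. The Frobenius therefore acts on the direct image sheaf of the family of compactified Jacobians. By the support theorem, its eigenvalues can be read off from a smooth fiber.

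The link between small $\hbar$ asymptotics and harmonic maps to buildings is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, and we use limits of norms as in Parreau \cite{Par}. The picture of a torus fibration defined by valuations goes back to Kontsevich and Soibelman \cite{KoS}. We prove the statements of this kind that we need.

Sections \ref{sec:KR} and \ref{sec:hilb} express the two sides of Theorem \ref{main} through the two filtrations. Sections \ref{sec:norms} and \ref{sec:stokes} compare the spaces, Section \ref{sec:frob} compares the filtrations, and Section \ref{sec:proof} concludes.

\section{Description of the varieties}\label{sec:var}

Let $G=\mathrm{GL}_n$, let $T$ be its diagonal torus, $\ft=\Lie T$, and $\bar T=T/\C^*$. A subscript $c$ denotes a maximal compact subgroup. Elements of $T$ or $\ft$ are \emph{regular} if their entries are distinct. Let $V=\Q^n$ be the permutation representation of $S_n$.

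\subsection{Spectral curves}
For $d\gg0$, let $A$ be the affine space of polynomials $a=w^n+\sum_{i\ge1}a_i(z)w^{n-i}$ with $\deg a_i\le id$. Each defines a projective curve $Y_a$ in the total space of $\cO(d)\to\mathbb P^1$. Let $g$ be its arithmetic genus.

Changing the coefficients of $f$ by multiples of a high power of $z$ changes neither the isomorphism class of $C$ nor the conjugacy class of $\be$. By Bertini's theorem we may thus assume that $f\in A$, and that $Y_f$ is integral and smooth away from the origin. (An Eisenstein condition at $z=\infty$ forces integrality.) After rescaling $z$, the roots of $f$ are distinct for $0<|z|\le2$. We only consider $a$ close to $f$. Let $C_a$ and $O_a$ be the parts of $Y_a$ over $|z|\le1$ and $|z|\ge1$. The $O_a$ form a topologically trivial family of connected smooth surfaces with boundary.

Let $M^\flat\to A$ be the family of compactified Jacobians of degree $0$. A point is a torsion-free sheaf $\cF$ of rank one on $Y_a$, or equivalently its pushforward $E$ to $\mathbb P^1$ with the map $\vp:E\to E(d)$ given by $w$. Let $M$ be the \emph{parabolic} version, in which we add a complete flag in the fiber $E_0$ preserved by $\vp(0)$. The flag orders the eigenvalues $\al\in\ft$ of $\vp(0)$, so we have a projective map
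\[
\pi:M\longrightarrow\tilde A:=A\times_{\ft/S_n}\ft\cong\ft\times A_0 .
\]
Here $A_0$ consists of the differences of elements of $A$ that vanish at $z=0$, and $(\al,a')$ corresponds to $\prod(w-\al_i)+(f-w^n)+a'$. Let $B_\ep\subset A_0$ be the closed ball of radius $\ep$, and put $M_{\al,\ep}=\pi^{-1}(\{\al\}\times B_\ep)$. Parabolic Hilbert schemes are defined in the same way, by applying this construction to the ideal sheaf.

\begin{lemma}\label{smooth}
Both $M$ and the relative parabolic Hilbert schemes of the curves $Y_a$ are smooth over $\ft$.
\end{lemma}
\begin{proof}
The obstruction to smoothness of $M^\flat\to[\mathfrak{gl}_n/\mathrm{PGL}_n]$, $\cF\mapsto\vp(0)$, lies in the second hypercohomology of $\mathcal End(E)(-1)\to\mathcal End(E)(d-1)$. This is Serre dual to $\Hom(\cF,\cF(-d-1))=0$. Base change along the Grothendieck--Springer map gives the claim for $M$. In large length the Abel--Jacobi map is smooth, which gives the claim for Hilbert schemes. Smaller lengths follow by adding distinct smooth points away from $z=0$.
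\end{proof}

\subsection{Removing the outer part}
Choose $\kappa$ disjoint arcs with ends on $\partial O_a$ which cut $O_a$ into a disc. They form a basis of $H_1(Y_a,C_a;\Z)$. If $r$ is the writhe of $\be$, a smooth $C_a$ has Euler characteristic $n-r$, so
\begin{equation}\label{kappa}
\kappa=2g+n-1-r .
\end{equation}
Let $K\cong(S^1)^\kappa$ be the group of flat unitary line bundles on $Y_a$ trivialized over $C_a$. It acts on $M$ by tensor product.

Over regular $\al$, let $M^\square\to M$ be the $\bar T_c$-bundle of choices of a real ray in each eigenline of $\vp(0)$. The group $K$ acts freely on $M^\square$. Indeed, an isomorphism $\cF\otimes L\cong\cF$ trivializes $L$ on the normalization of $Y_a$, and this trivialization is flat because $L$ is unitary. If the rays are preserved, it is the same positive constant on every component of the normalization of $C_a$. We put
\[
N=M^\square/K .
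\]
The group $T_c\rtimes S_n$ acts on $N$, with $S_n$ permuting the entries of $\al$.

\subsection{Stokes data}
We work on the universal cover of the punctured disc, with $z=\rho e^{i\theta}$. A smooth path is \emph{progressive} for a polynomial with roots $\la_i(z)$ if the $n$ forms $\re(\la_i\,dz/z)$ take distinct values on each of its tangent vectors. For the roots of $f$, put
\[
h_i(z)=\re\int_0^z\la_i\,\frac{dz}z .
\]
Each difference $h_i-h_k$ equals $\rho^p\eta(\rho^{1/n!},\theta)$, where $p>0$, $\eta$ is real analytic, and $\eta(0,\theta)$ is a nonzero multiple of $\cos(p\theta+\mathrm{const})$. So after rescaling $z$, the locus in $0<\rho\le1$ where two of the $h_i$ agree is a disjoint union of curves $\theta=\theta_j(\rho)$, $j\in\Z$. These are Puiseux series with $\theta_j<\theta_{j+1}$ and $\theta_{j+s}=\theta_j+2\pi$ for some $s$. Let $\Sigma_j$ be the open sector between $\theta_j$ and $\theta_{j+1}$. Our fundamental domain is the closure of $\Sigma_0\cup\dots\cup\Sigma_{s-1}$.

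\begin{lemma}\label{sectors}
After a further rescaling, the following hold.
\begin{enumerate}
\item Across $\theta_j$ the order of the $h_i$ changes by the longest element $w_j$ of a Young subgroup. The braid $\be$ is conjugate to the product of the positive lifts of $w_1,\dots,w_s$.
\item Every point of $\Sigma_j$ lies on a progressive path in $\Sigma_j$ parametrized by $\rho\in(0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Dividing the coefficient of $z^p$ in each $\la_i$ by $p^\si$, for $0\le\si\le1$, is an isotopy from $\be$ to the braid of the functions $\int_0^z\la_i\,dz/z$. At a zero of $h_i-h_k$ its $\theta$-derivative is $-\im(\la_i-\la_k)$. This is nonzero and has the sign of $-\im\int_0^z(\la_i-\la_k)\,dz/z$. So all crossings are transverse and positive, which gives (1).

For (2), take the paths $\theta=(1-\si)\theta_j+\si\theta_{j+1}$ with $0<\si<1$. Near the closed sector, $h_i-h_k$ is $\rho^p$ times an analytic unit times a product of factors $\theta-\theta_{j'}(\rho)$. On our path each factor is a convex combination of two fixed Puiseux series of the same sign, one of which may be zero. Hence the derivative of $\log|h_i-h_k|$ with respect to $\log\rho$ is at least $p-o(1)$ as $\rho\to0$, uniformly in $\si$.
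\end{proof}

\begin{defi}
For regular $t\in T$, let $X_t$ be the variety of sequences $x=(F_j)_{j\in\Z}$ of complete flags in $\C^n$ such that $(F_{j-1},F_j)$ has relative position $w_j$ and $F_{j+s}=t^{-1}F_j$.
\end{defi}

The torus $T$ acts on $X_t$. Reduced expressions for the $w_j$ give a word $\Bi$ of length $r$, and identify $X_t$ with the variety of such sequences in simple relative positions. For a subword $\Bj$ of $\Bi$, let $\bar X_t(\Bj)$ be the projective variety in which consecutive flags may coincide, and must do so at the omitted letters.

The graph of $t^{-1}$ is transverse to the $G$-orbits on pairs of flags, because $\operatorname{Ad}t$ fixes no nonzero nilpotent. Therefore $\bar X_t(\Bi)$ is smooth of dimension $r$, and the complement of $X_t$ is a simple normal crossings divisor with closed strata $\bar X_t(\Bj)$. This holds relatively over the regular locus $T^{\mathrm{reg}}$.

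\section{HOMFLYPT homology via weights}\label{sec:KR}

\subsection{}
We need the variant of equivariant cohomology dual to the compactly supported one. For a compact torus $\bT$, let $E\bT$ be a product of spheres $S^{2D+1}$, one for each circle factor, and let $e$ be the complex dimension of $E\bT/\bT$. Put
\[
\bH^k_\bT(Y)=H^{k+2e}(Y\times_\bT E\bT)(e).
\]
For fixed $k$ this is independent of large $D$, and we always take $D$ large. The Tate twist matters only for algebraic actions of the complexified torus on varieties or quotient stacks. We use three standard properties.
\begin{itemize}
\item The cells of $E\bT/\bT$ give a spectral sequence
\begin{equation}\label{borel}
\bigoplus_kH^*(Y)\otimes\Sym^k(\Lie\bT)[2k](k)\Longrightarrow\bH^*_\bT(Y).
\end{equation}
\item If $Y$ is a smooth variety of dimension $r$, then $\bH^k_\bT(Y)=H^{2r-k}_{\bT,c}(Y)^*(-r)$.
\item If a subtorus $\bT'$ of rank $b$ acts freely, then
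\begin{equation}\label{free}
\bH_\bT^{k+b}(Y)(b)\cong\bH^k_{\bT/\bT'}(Y/\bT')\otimes\textstyle\bigwedge^b\Lie\bT' .
\end{equation}
\end{itemize}

\subsection{}
The next statement is a regular semisimple version of the Springer-theoretic formulas of Trinh \cite{Tri} and Bezrukavnikov--Tolmachov \cite{BT}. We include a proof because the precise form matters for links.

\begin{prop}\label{KR}
The monodromy of $\gr^WH^*_{T,c}(X_t)$ over $T^{\mathrm{reg}}/S_n$ factors through $S_n$, and
\[
\Hom_{S_n}\big(\textstyle\bigwedge^mV\otimes\sgn,\ \gr^W_{2l}H^{r+2l-j}_{T,c}(X_t)\big)\cong\HHH^{m,j,l-m}(\be).
\]
\end{prop}
\begin{proof}
Let $R_\Bj$ be the Bott--Samelson bimodule of a subword $\Bj$, generated in degree $0$. It is the $B\times B$-equivariant cohomology of the Bott--Samelson variety $G_\Bj\to G$, where $B$ is the Borel subgroup. By \cite[Theorems 1.2 and 1.6]{WW1}, $\HH_*(R_\Bj)\cong H^*_B(G_\Bj)$ for the conjugation action. Since $R_\Bj$ is pure, the Eilenberg--Moore spectral sequence makes this a natural isomorphism
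\[
\HH_k(R_\Bj)_{e}\cong\gr^W_{2e}H_B^{2e-k}(G_\Bj).
\]

Allow $t$ in the definition of $\bar X_t(\Bj)$ to be any element of $G$. The total space is smooth and proper over $G$, and its quotient by $G$ is $[G_\Bj/B]$. Let $\cA_\Bj$ be the direct image of its constant sheaf. This is a sum of shifted unipotent character sheaves, and for $\mathrm{GL}_n$ all of these are summands of the Grothendieck--Springer sheaf \cite{Lus}.

For the Grothendieck--Springer sheaf, restriction of equivariant cohomology to the regular semisimple locus is the injection $H^*(T)\otimes R\to H^*(T^{\mathrm{reg}})\otimes R$. Taking summands, we see that $H^*_T(\bar X_t(\Bj))$ is a constant local system on $T^{\mathrm{reg}}$, and that $H^*_G(G,\cA_\Bj)$ injects into $H_T^*(T^{\mathrm{reg}},\cA_\Bj)^{S_n}$. The Leray filtration of the latter induces a filtration with graded pieces $(H^k(T)\otimes H^i_T(\bar X_t(\Bj)))^{S_n}$. Such a piece has degree $k+i$ and weight $2k+i$. Hence
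\[
\big(\textstyle\bigwedge^kV\otimes H_T^{2l}(\bar X_t(\Bj))\big)^{S_n}\cong\HH_k(R_\Bj)_{l+k}\cong\HH^{n-k}(R_\Bj)_{l+k-n},
\]
naturally with respect to omitting letters.

Take $k=n-m$. The weight $2l$ row of the weight spectral sequence of $X_t\subset\bar X_t(\Bi)$ is the complex of the groups $H^{2l}_T(\bar X_t(\Bj))$ with their restriction maps. The isomorphisms above turn it into $\HH^m(F(\be))_{l-m}$, shifted by $r$.
\end{proof}

\section{Hilbert schemes via perverse sheaves}\label{sec:hilb}

\subsection{}
We normalize perversity so that local systems in degree $0$ are perverse. Let $\cL$ be the local system $H^1(Y_a)$ on the locus of smooth curves with regular $\al$. Let $I_i$ be the intermediate extension of $\bigwedge^i\cL$ to $\tilde A$.

We use the support theorem \cite{MiS,MY}: for a family of integral locally planar curves over a smooth base, if the relative Hilbert schemes are smooth, then their direct images and that of the compactified Jacobian are sums of shifted intersection complexes of full support.

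Call a complex on $\tilde A$ \emph{transverse} if its microsupport contains no nonzero covector pulled back from $\ft$. By Lemma \ref{smooth} and \cite[5.4.4]{KS}, the direct images from $M$ and from the parabolic Hilbert schemes of the $Y_a$ are transverse. So none of their simple summands is supported over a proper subvariety of $\ft$. Over regular $\al$ the support theorem applies, so all summands have full support. In particular
\[
\cP:=R\pi_*\Q\cong\bigoplus_{i=0}^{2g}I_i[-i].
\]
The perverse filtration $P_i$ on cohomology is the image of ${}^p\tau_{\le i}\cP$. For regular $\al$, the restriction of $I_i$ to $\{\al\}\times A_0$ is again an intermediate extension, by transversality and the support theorem for this slice.

\begin{lemma}\label{slice}
Let $\cA$ be built from the $I_i$ by finitely many shifts and cones. For all small $\ep$ and all $\al$ small in terms of $\ep$, the cohomology of $\cA$ on $\{\al\}\times B_\ep$, or on its interior, is canonically isomorphic to the stalk cohomology at the origin. These isomorphisms trivialize a local system in $\al$.
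\end{lemma}
\begin{proof}
It suffices to treat $I_i$. By transversality, the part of its microsupport over $\al=0$ maps properly onto a closed conic isotropic subset of $T^*A_0$. This subset avoids the conormals of all small spheres \cite[8.3.11, 8.3.12]{KS}. For radii in a compact interval the same is then true for all small $\al$. Hence the direct image to $\ft$ of the restriction to $\ft\times B_\ep$ has microsupport in the zero section near $0$, and the cohomology of a slice does not change with the radius in that interval \cite[\S5.4]{KS}. Proper base change at $\al=0$ finishes the proof.
\end{proof}

Our complexes will all be pulled back from $A$ over the locus of regular $\al$. The lemma then gives an action of $S_n$ on their stalks at the origin, which is the monodromy action on the cohomology of the slices.

Let $\cH_l$ be the direct image of $\Q$ from the family of parabolic subschemes of length $l$ supported in $C_a$. This family is proper over $\tilde A$.

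\begin{lemma}\label{nested}
We have $\Hom_{S_n}\big(\bigwedge^mV,H^{j+m(m-1)}(\cH_l)_0\big)\cong H^j(C^{[l,l+m]})$.
\end{lemma}
\begin{proof}
A radial isotopy shrinks $C_f$ into any neighborhood of its singular point, so the stalk is the cohomology of the punctual parabolic Hilbert scheme. The action of $S_n$ is the Springer action, since both extend the deck transformations over regular $\al$.

Now $\bigwedge^mV$ is induced from $\sgn\boxtimes1$ on $S_m\times S_{n-m}$. Forget all of the flag in $J/zJ$ except the subspace $I/zJ$ of codimension $m$. The trivial part of the Springer sheaf of $\mathfrak{gl}_{n-m}$ is the constant sheaf. The sign part for $\mathfrak{gl}_m$ is the skyscraper at $0$ in degree $m(m-1)$. So we obtain the shifted cohomology of the locus where $w$ acts by zero on $J/I$, which is $C^{[l,l+m]}$.
\end{proof}

\subsection{Two Koszul complexes}
We use Beilinson's $t$-structure on the filtered derived category \cite[Appendix]{Bei}, \cite[3.1.8]{BBD}. With increasing filtrations, its truncation $\tau_{\le i}$ acts on $\gr_k$ by ${}^p\tau_{\le i-k}$. Its heart consists of the objects with every $\gr_k[-k]$ perverse, and the connecting maps give an equivalence from the heart to complexes of perverse sheaves.

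From now on $\bT=S^1\times K$, where $S^1$ acts trivially on $M$. Let $\cE$ be the direct image on $\tilde A$ that computes $\bH^*_\bT(M)$. As in \eqref{borel} it is filtered, with $\gr_k\cE=\cP\otimes\Sym^k(\Lie\bT)[2k]$ for $k\le D$. Let $\cE^{\ge l}=\tau_{\le2g-l}\cE$, and let $\cE^l$ be the cone of $\cE^{\ge l+1}\to\cE^{\ge l}$. For $l\le D$ we get
\[
\gr_k\cE^l=I_{2g-l+k}\otimes\Sym^k(\Lie\bT)\,[l-2g+k].
\]

\begin{prop}\label{koszul}
There is an isomorphism $\cE^l\cong\cH_l[2l-2g]$, which is $S_n$-equivariant over regular $\al$.
\end{prop}
\begin{proof}
Adding a point of $\partial C_a$ to a subscheme defines a pullback $\cH_l\to\cH_{l-1}$. On singular cochains these maps commute strictly. Let $\xi_0$ be one of them, and let $\xi_1,\dots,\xi_\kappa$ be the differences of the maps for the two ends of each arc. Let $U$ be the vector space with basis $\xi_0,\dots,\xi_\kappa$, and form the Koszul complex
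\[
\mathcal K_l=\bigoplus_b\cH_{l-b}\otimes\textstyle\bigwedge^bU^*[-b].
\]

We claim that $\mathcal K_l\cong I_l[-l]$. Let $Y'$ be the union of $C_a$ and the arcs. The Koszul complex of $\xi_1,\dots,\xi_\kappa$ computes the cohomology of the space of subschemes supported in $Y'$ with at most one point in each open arc. The last condition can be dropped, because $H^*_c(\Sym^b\R)=0$ for $b\ge2$. Moreover $Y'$ is a deformation retract of $Y_a\setminus p$, for a holomorphic section $p$ of the outer part.

The subschemes containing $p$ form a smooth divisor in the relative parabolic Hilbert scheme of the $Y_a$. Its Gysin map induces maps between semisimple perverse sheaves of full support. On smooth curves it is injective with cokernel $\bigoplus_{i\le l}\bigwedge^i\cL[-i]$. So the direct image for $Y'$ has perverse cohomology $I_i$ in each degree $i\le l$, and nothing else. The map $\xi_0$ is an isomorphism in the degrees $i<l$, as one sees on smooth curves. This proves the claim.

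The standard Koszul resolution gives $\cH_l\cong\bigoplus_k\mathcal K_{l-k}\otimes\Sym^kU^*$, with an additional differential that moves a factor from $\Sym U^*$ to $\bigwedge U^*$. Filtering by $k$ gives
\[
\gr_k\cH_l=I_{l-k}\otimes\Sym^kU^*\,[k-l].
\]
Thus $\cH_l[l]$ and $\cE^l[2g-l]$ lie in Beilinson's heart. Both are complexes of intermediate extensions, so it is enough to compare them on smooth curves.

There the rational chains on $\bigsqcup_l\Sym^lC_a$ are the free graded commutative algebra on the chains of $C_a$. The Koszul construction adjoins one generator for each arc and kills a base point. So the element of $U^*$ dual to an arc acts on $\bigwedge^*\cL$ by exterior product with the dual class in $H^1(Y_a)$, and the element dual to $\xi_0$ acts by zero.

In the complex for $\cE^l$, the space $\Lie\bT=\Q\oplus H^1(Y_a,C_a)\cong U^*$ acts on $H^*(\operatorname{Jac}Y_a)$ by contraction. It does so through the same map to $H^1(Y_a)=H_1(\operatorname{Jac}Y_a)$. Poincar\'e duality on the Jacobian exchanges contraction with exterior product, and so identifies the two complexes. Over regular $\al$ the whole construction is pulled back from $A$.
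\end{proof}

\section{Norms and their limits}\label{sec:norms}

\subsection{}
An injective matrix $u$ with $n$ columns defines a Hermitian norm $y\mapsto|uy|$ on $\C^n$, which we denote by the same letter. Given $\hbar>0$ and two norms, put
\[
\de_k(u,v)=\hbar\log\big\|\mathrm{id}:(\textstyle\bigwedge^k\C^n,u)\to(\bigwedge^k\C^n,v)\big\|,\qquad d(u,v)=\max\{\de_1(u,v),\de_1(v,u)\}.
\]
Then $\de_k(v,u)=\de_{n-k}(u,v)-\de_n(u,v)$. The metric $d$ is comparable to $\hbar$ times the usual Riemannian metric of nonpositive curvature. Riemannian geodesics are also geodesics for $d$.

Our estimates will be proved by contradiction, using sequences with $\hbar\to0$. All limits are taken along a fixed nonprincipal ultrafilter. For a sequence $c$ of complex numbers of size $e^{O(1)/\hbar}$, put $\log\|c\|=\lim\hbar\log|c|$. These sequences, modulo those with $\|c\|=0$, form a non-archimedean valued field $\bK$.

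In the same way, a sequence of norms at bounded distance from the standard one defines a \emph{limit norm} on $\bK^n$, and the $\de_k$ pass to the limit. Limit norms form a complete metric space, being an ultralimit of metric spaces. Any two have a common orthogonal basis, by the singular value decomposition.

\begin{lemma}\label{between}
Suppose limit norms satisfy $\de_k(u^-,u)+\de_k(u,u^+)=\de_k(u^-,u^+)$ for all $k$. Let $y_1,\dots,y_n$ be orthonormal for $u^-$ and orthogonal for $u^+$, in order of decreasing $u^+$-length. Then this basis is orthogonal for $u$, and $\log\|y_1\wedge\dots\wedge y_k\|_u=\de_k(u^-,u)$.
\end{lemma}
\begin{proof}
Put $b_k=\de_k(u^-,u)$. Comparison with $u^-$ gives $\log\|y_1\wedge\dots\wedge y_k\|_u\le b_k$. Comparison with $u^+$ gives $\log\|y_{k+1}\wedge\dots\wedge y_n\|_u\le b_n-b_k$. The product of these two wedges has logarithmic length exactly $b_n$. So both bounds are equalities, and the two subspaces are orthogonal for $u$. This holds for every $k$.
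\end{proof}

We also need a standard estimate for linear systems.

\begin{lemma}\label{growth}
Let $B_\hbar$ be matrix functions on $[0,1]$ converging uniformly to a smooth $B$. Let $\mu$ be a continuous function that is nowhere the real part of an eigenvalue of $B$. Let $E_-$ be the sum of the generalized eigenspaces with real part below $\mu$. Suppose $\hbar y'=B_\hbar y$ and $|y(0)|=1$. If $\lim y(0)\notin E_-(0)$, then $\lim\hbar\log|y(1)|\ge\int_0^1\mu$. If $E_-$ is the whole space, the opposite inequality holds.
\end{lemma}
\begin{proof}
Let $E_+$ be the sum of the other generalized eigenspaces. Choose smooth metrics for which the Hermitian part of $B-\mu$ is positive on $E_+$ and negative on $E_-$. For fixed $c>0$, the function $e^{-2\int\mu/\hbar}(|y_+|^2-c|y_-|^2)$ is increasing when $\hbar$ is small, because the error terms in $\hbar$ times its derivative are relatively $o(1)$. This gives the second claim at once. For the first, choose $c$ so that the initial value has a positive limit.
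\end{proof}

\subsection{Fields}
Let $\D_\rho$ be the open disc of radius $\rho$. A \emph{field} on $\D_\rho$ is a holomorphic $n\times n$ matrix function $\vp$ such that $\vp(0)$ has distinct eigenvalues, together with an ordered basis of unit eigenvectors of $\vp(0)$. We take fields up to the action of $\mathrm U(n)$. The group $T_c\rtimes S_n$ acts on the eigenvectors.

Write $\al\in\ft$ for the eigenvalues of $\vp(0)$ and $\chi(\vp)$ for the characteristic polynomial. Let $\cU(\rho,b,\ep)$ be the space of fields on $\D_\rho$ with $\|\vp\|\le b$, for which the coefficients of $\chi(\vp)-f$ are bounded by $\ep$.

Put $\tau=(0,1,\dots,n-1)/n$ and $t_0=e^{2\pi i\tau}$. Fix a compact, semialgebraic, $S_n$-stable set $\Theta\subset T^{\mathrm{reg}}$ containing $T_ce^{-2\pi\tau}$ and all $w(t_0)e^{-2\pi\si\tau}$ with $w\in S_n$ and $0\le\si\le1$. We call $(\al,\hbar)$
\begin{itemize}
\item \emph{admissible} if $t=e^{2\pi i\al/\hbar}$ lies in $\Theta$;
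\item \emph{standard} if $\al=(1+nk)\hbar\tau$ for an integer $k\ge0$.
\end{itemize}
In the standard case $\al$ is real and $t=t_0$, and we may let $\hbar\to0$ with $\al$ fixed. We put $X=X_{t_0}$.

In the admissible case, $\hbar z\Psi'=\vp\Psi$ has a solution $\Psi=\Gamma(z)z^{\al/\hbar}$ with $\Gamma$ holomorphic and invertible, such that the columns of $\Gamma(0)$ are positive multiples of the given eigenvectors. Its monodromy is $t$. We \emph{normalize} it so that its columns have length $1$ at a base point $z_*>0$. We regard $\Psi$ as a family of norms on $\C^n$.

If $\|\vp\|\le b$, this family is $b$-Lipschitz in $\log z$. Moreover
\begin{equation}\label{bounded}
d(\Psi(z),z^{\al/\hbar})\ \text{is bounded on the fundamental domain, uniformly in $\vp$ and small $\hbar$.}
\end{equation}
To see this, note that $\Psi(z_*)t\Psi(z_*)^{-1}$ has norm at most $e^{2\pi b/\hbar}$. The projections onto the columns of $\Psi(z_*)$ are polynomials in this matrix with bounded coefficients. So $\Psi(z_*)^{\pm1}$ has norm $e^{O(1)/\hbar}$. The same bound for $\Gamma^{\pm1}$ follows on $|z|\ge z_*$ from the Lipschitz property, and inside from the maximum principle.

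\begin{defi}
Let $a$ be a monic polynomial in $w$ with holomorphic coefficients and generically distinct roots $\la_i$. A continuous family of limit norms $u(z)$ is \emph{of type $a$} if, near each point where the roots are distinct, there is a basis $y_i$ of $\bK^n$ that is orthogonal for all $u(z)$ and satisfies $\log\|y_i\|_{u(z)}=\re\int^z\la_i\,dz/z+\mathrm{const}$.
\end{defi}

\begin{lemma}\label{type}
\begin{enumerate}
\item For a bounded sequence of admissible fields with $\chi(\vp)\to a$, the limit $u=\lim\Psi$ satisfies
\begin{equation}\label{wkb}
\de_k(u(z),u(z'))=\text{the sum of the $k$ largest of the numbers }\re\int_z^{z'}\la_i\,\frac{dz}z
\end{equation}
along every progressive path.
\item A continuous family satisfying \eqref{wkb} along progressive paths of less than one turn is of type $a$. The neighborhoods in the definition depend only on $a$.
\item If the limit $u$ of a bounded sequence of admissible fields is of type $a$, then $\chi(\vp)\to a$.
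\end{enumerate}
\end{lemma}
\begin{proof}
By Montel's theorem, a bounded sequence of fields has a locally uniform limit. For (1), apply Lemma \ref{growth} to $\bigwedge^k\Psi$, with $\mu$ just below and just above the largest real part.

For (2), choose a short progressive segment from $z^-$ to $z^+$ with the given point at its middle. Every nearby $z$ lies on a nearby progressive path with the same ends. Apply Lemma \ref{between} to $u(z^-),u(z),u(z^+)$.

For (3), let $\la'_i$ be the eigenvalues of $\lim\vp$. Apply Lemma \ref{growth} on short segments, with constant $\mu$. It shows that the derivative of $\de_k(u(z),u(ze^{\si\zeta}))$ at $\si=0^+$ is the sum of the $k$ largest $\re(\zeta\la'_i)$. For generic $z$, the multisets $\{\re\zeta\la_i'\}$ and $\{\re\zeta\la_i\}$ thus agree for every $\zeta\in\C$. Hence $\{\la_i'\}=\{\la_i\}$.
\end{proof}

\subsection{Filling loops}
In this subsection $(\al,\hbar)$ is standard and $|\al|\le1$. A \emph{loop} on the circle $|z|=\rho$ is a continuous, piecewise smooth family of norms with $u(\theta+2\pi)=u(\theta)t_0$. Its speed is measured with $d$. In families of loops the break points are fixed.

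\begin{lemma}\label{fill}
Each loop $u$ is the boundary value of a family $\Psi=\Gamma z^{\al/\hbar}$, with $\Gamma$ holomorphic in $\D_\rho$ and continuous and invertible on its closure. This family is unique up to $\mathrm U(n)$. The field $\fl(u)=\hbar z\Psi'\Psi^{-1}$, with eigenvectors along the columns of $\Gamma(0)$, depends continuously and $T_c$-equivariantly on $u$. If $u$ has speed at most $b$, then
\[
\|\fl(u)(z)\|\le b'(1-|z|/\rho)^{-1/2},
\]
where $b'$ depends only on $b$ and $n$.
\end{lemma}
\begin{proof}
The family $uz^{-\al/\hbar}$ is a periodic Hermitian metric. We use the spectral factorization theorem \cite{CG}: a positive definite matrix function on the circle, of Sobolev class $H^1$, equals $\Gamma^*\Gamma$ with $\Gamma^{\pm1}$ of the same class and holomorphic inside. The factor is unique up to $\mathrm U(n)$ and depends continuously on the data.

Write $\vp=\fl(u)=\sum_k\vp_k(z/\rho)^k$, which is square integrable on the circle. There $\hbar\partial_\theta(\Psi^*\Psi)=i\Psi^*(\vp-\vp^*)\Psi$, so $\|\vp-\vp^*\|\le2b$. Parseval's identity bounds $\sum_{k\ge1}\|\vp_k\|^2$ and $\vp_0-\vp_0^*$. The identity $\operatorname{tr}\vp_0^2=\sum\al_i^2$ then bounds $\vp_0+\vp_0^*$. The Cauchy--Schwarz inequality gives the estimate.
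\end{proof}

The next lemma is the reason that a spectral curve can be recovered from growth rates.

\begin{lemma}\label{rigid}
Let $u$ be a family of type $a$, continuous on $0<|z|\le\rho$, with monodromy $t_0$ and at bounded distance from $\lim z^{\al/\hbar}$. Suppose a sequence of loops of bounded speed converges to $u$ on $|z|=\rho$. Then their fillings $\Psi$ converge to $u$, and $\chi(\vp)\to a$ locally uniformly on $\D_\rho$.
\end{lemma}
\begin{proof}
Let $v=\lim\Psi$. The bound of Lemma \ref{fill} is integrable along radii, so $v$ is continuous up to the circle, where it equals $u$. By the maximum principle for $\Gamma^{\pm1}$, it is at bounded distance from $\lim z^{\al/\hbar}$, and hence from $u$. In a local basis for $u$,
\[
\de_1(u(z),v(z))=\max_i\Big(\lim\hbar\log|\Psi(z)y_i|-\log\|y_i\|_{u(z)}\Big).
\]
The first term is subharmonic and the second is harmonic. So $\de_1(u,v)$ is a bounded continuous function on the punctured disc, subharmonic off a discrete set and zero on the boundary. It is therefore at most $0$. The same argument for the dual norms gives $\de_1(v,u)\le0$. Thus $v=u$, and Lemma \ref{type}(3) applies on each smaller disc.
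\end{proof}

\section{The Stokes map}\label{sec:stokes}

\subsection{Norms attached to Stokes data}
Let $x=(F_j)\in X_t$ and $z\in\overline\Sigma_j$. Let $u_x(z)$ be the positive matrix that acts on the orthogonal complement of $F_j^{k-1}$ in $F_j^k$ by $e^{h/\hbar}$, where $h$ is the $k$th smallest of the $h_i(z)$. The definitions for adjacent sectors agree on their common boundary, by Lemma \ref{sectors}(1). If $t=t_0$, the restriction of $u_x$ to a circle is a loop of speed at most $\max|\la_i|$.

Let $\size(x)\ge1$ be the product, over $1\le j\le s$ and all $U=F_{j-1}^k$ and $U'=F_j^{k'}$, of the norms of the canonical isomorphisms
\[
\det(U\cap U')\otimes\det(U+U')\to\det U\otimes\det U'.
\]
This is a proper semialgebraic function on $X_t$. A sequence has size $e^{o(1)/\hbar}$ exactly when its flags keep their relative positions over the residue field of $\bK$. In that case two adjacent flags have a common adapted basis of $\bK^n$ which is orthonormal for the standard norm. So $\lim u_x$ is of type $f$.

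For each radius $\rho$, choose points $z_j(\rho)\in\Sigma_j$ on that circle, for $0\le j<s$. Let $c(\rho)>0$ be the smallest gap between the $h_i$ at these points. Comparing the lengths of a unit vector of $F_j^k$ in the two norms shows that
\begin{equation}\label{close}
d\big(u_x(z_j(\rho)),u_{x'}(z_j(\rho))\big)\le\ga\ \text{ for all }j\quad\Longrightarrow\quad\operatorname{dist}(x,x')=O\big(e^{(\ga-c(\rho))/\hbar}\big).
\end{equation}
Here we embed the product of flag varieties $\mathrm U(n)$-equivariantly in a Euclidean space.

By the \L ojasiewicz inequality there is a constant $\nu$ with the following property. For $t\in\Theta$ and $L\ge2$, the nearest point projection to $X_t$ is defined and continuous within distance $L^{-\nu}$ of $\{\size\le L\}$, and takes values in $\{\size\le2L\}$. Projecting straight segments gives the next lemma.

\begin{lemma}\label{unique}
For each $\rho$ there is $\ga(\rho)>0$ such that the following holds for small $\hbar$. Two equivariant maps $x,x'$ to $X_t$, of size at most $e^{\ga(\rho)/\hbar}$, are equivariantly homotopic if $u_x$ and $u_{x'}$ are within $\ga(\rho)$ at all $z_j(\rho)$.\qed
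\end{lemma}

\subsection{From fields to Stokes data}

\begin{prop}\label{stokes}
For each $\rho\le1$ there is $\rho^\flat\in(0,\rho)$ with the following property. Fix $b,\ga>0$ and $0<\rho'\le\rho^\flat$, and then any sufficiently small $z_*$. For small $\ep$ and $\hbar$ there is a continuous $T_c\rtimes S_n$-equivariant map $\vp\mapsto\st(\vp)\in X_t$ on the admissible part of $\cU(\rho,b,\ep)$, such that
\[
\size(\st\vp)\le e^{\ga/\hbar},\qquad d\big(\Psi(z),u_{\st\vp}(z)\big)\le\ga
\]
for all $z$ in the fundamental domain with $\rho'\le|z|\le\rho^\flat$.
\end{prop}
\begin{proof}
Consider a sequence of such fields with $\ep,\hbar\to0$, and let $u=\lim\Psi$. We first show that $u$ comes from Stokes data near the origin.

\emph{The vertex.} By Lemma \ref{type}, $u$ is of type $f$. As the forms $\la_i\,dz/z$ are integrable at $0$, the norms $u(z)$ tend to a limit norm $u_0$ as $z\to0$. This norm is invariant under $t$. The coordinate projections are polynomials in $t$ with bounded coefficients, so the coordinate basis is orthogonal for $u_0$. Multiplying $\Psi$ on the right by a positive diagonal matrix $\Delta$, we may assume that $u_0$ is standard. By \eqref{wkb} and Lemma \ref{sectors}(2), $\de_k(u_0,u(z))$ is the sum of the $k$ largest $h_i(z)$.

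\emph{Local flags.} Cover the circle $|z|=\rho/2$ periodically by discs as in Lemma \ref{type}(2), each meeting at most one curve $\theta_j$. On each disc scale the basis so that $\log\|y_i\|_{u(z)}=h_i(z)$. Fix a disc and a sector that meets it, and number the roots so that $h_1<\dots<h_n$ there. Then
\[
-\sum_{i\le k}h_i(z)=\de_k(u(z),u_0)=\max_{|I|=k}\Big(\log\|y_I\|_{u_0}-\sum_{i\in I}h_i(z)\Big),
\]
where $y_I=\bigwedge_{i\in I}y_i$. Some $I$ attains the maximum on an open set. The harmonic function $\sum_Ih_i-\sum_{i\le k}h_i$ is then constant, and it tends to $0$ at the origin. So $I=\{1,\dots,k\}$ and
\begin{equation}\label{unit}
\|y_1\wedge\dots\wedge y_k\|_{u_0}=1 .
\end{equation}

Let $F$ be the flag spanned by these initial segments. For $z$ in the disc and the sector, take a basis $e_i$ that is orthonormal for $u_0$ and orthogonal for $u(z)$, with logarithmic lengths $h_i(z)$. The matrix expressing the $y_i$ in this basis preserves $u(z)$. By \eqref{unit} and the strict inequalities between the $h_i$, its leading principal minors have absolute value $1$. Gaussian elimination therefore writes it as a lower unipotent matrix times an upper triangular one, both preserving $u(z)$. The first factor also preserves $u_0$, so we may take the $e_i$ adapted to $F$.

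Thus $u(z)$ is the norm built from $F$ as in the definition of $u_x$. By Lemma \ref{between}, the same holds at every point of the progressive path from $0$ to $z$.

\emph{Gluing.} A disc that crosses $\theta_j$ gives two flags in relative position $w_j$. They keep this position over the residue field. Indeed, within each block of $w_j$, equation \eqref{unit} for the two orders shows that complementary steps of the two flags are orthogonal for $u_0$.

As in \eqref{close}, flags from different discs in one sector agree modulo the elements of absolute value at most $e^{-c}$, where $c>0$ depends only on the cover. So we have a point of $X_t$ modulo this ideal. The family of the $X_t$ is smooth over $T^{\mathrm{reg}}$. Apply Hensel's lemma in the valuation ring of sequences of size at most $e^{o(1)/\hbar}$, inside the algebraically closed ultrapower of $\C$. It lifts our point to a sequence $x\in X_t$ of size $e^{o(1)/\hbar}$.

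Choose $\rho''\le\rho/2$ so that all $|h_i-h_k|<c$ on $|z|\le\rho''$. The changes made to the flags do not affect the norms there. Hence $u=\lim u_x$ on $0<|z|\le\rho''$.

\emph{A continuous choice.} At $z_*$ this equality shows that $\lim d(\Delta,1)\le\max|h_i(z_*)|$. Undoing the rescaling therefore changes the distances and $\hbar\log\size$ by $O(\max|h_i(z_*)|)$. Fix $\ga'$ much smaller than $\ga$ and $c(\rho'')/\nu$, and take $z_*$ small. Arguing by contradiction, for small $\ep$ and $\hbar$ every field has a point $x$ of size less than $e^{\ga'/\hbar}$ with $d(\Psi,u_x)<\ga'$ on $\rho'\le|z|\le\rho''$.

These conditions are open, and by \eqref{close} any two such points are within $O(e^{(2\ga'-c(\rho''))/\hbar})$. Average local choices with a partition of unity and over the compact group, and project to $X_t$. Take $\rho^\flat\le\rho''$ such that all $|h_i-h_k|<c(\rho'')/2$ on $|z|\le\rho^\flat$. On that disc the averaging changes $u_x$ by $o(1)$.
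\end{proof}

\subsection{Between sheaves and fields}

\begin{lemma}\label{extend}
There is a continuous $T_c\rtimes S_n$-equivariant map $\iota$ from $N$ to uniformly bounded fields on $\D_1$, which preserves $\al$ and the characteristic polynomial. For any $\rho\le1$, any $b$ exceeding this bound, and small $\ep$, there is an equivariant map $\ex:\cU(\rho,b,\ep)\to N$ preserving $\al$, such that:
\begin{enumerate}
\item $\pi(\ex\vp)$ is a continuous function of $(\al,\chi(\vp))$, and equals this pair when $\chi(\vp)\in A$;
\item $\ex\circ\,\iota$ is equivariantly homotopic to the identity over $\tilde A$;
\item on $\D_{\rho/2}$, the map $\iota\circ\ex$ is equivariantly homotopic to the identity through fields with the same $\al$, which are uniformly bounded and whose characteristic polynomials tend to $f$ as $\ep\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We make all choices for matrix functions without eigenvectors, equivariantly for $\mathrm U(n)$ and without changing the pair $(E_0,\vp(0))$. The eigenvectors are then carried along. The parameter spaces for these choices are compact, by Montel's theorem, so the bounds are uniform as $\al\to0$.

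Normalize the universal sheaf on $M^\flat$ at a point of $\partial C_a$. Choose a $K$-invariant metric on the universal bundle $E$ over the unit circle. Spectral factorization gives a holomorphic frame on the disc, unique up to $\mathrm U(n)$. This defines $\iota$.

To define $\ex$, we first move $\chi(\vp)$ into $A$. Work with bounded holomorphic coefficients on $\D_{3\rho/4}$. For a monic $a$ and a polynomial $p$ of degree less than $n$, let $a^p$ be the characteristic polynomial of $w+zp$ modulo $a$. The derivative in $p$ at $(f,0)$ is $p\mapsto-zp\,\partial_wf$ modulo $f$. It is injective, and its image contains all multiples of a power of $z$ depending only on the germ. As $d\gg0$, it is transverse to $A$. The implicit function theorem gives a continuous $p(a)$ with $a^{p(a)}\in A$, and with $p(a)=0$ for $a\in A$. We replace $\vp$ by $\vp+zp(z,\vp)$, to which it is joined by a segment.

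Now $\vp$ defines a sheaf on the part of some $Y_a$ over $|z|\le2\rho/3$. For small $\ep$, replacing $C_a$ by this part does not change $K$. The extensions of the sheaf to $Y_a$ of degree $0$ form a torsor for the group $\mathcal G$ of degree $0$ line bundles trivialized on this part. They can be chosen continuously near any $\vp$, by gluing with a generator along the boundary.

An element of $\mathcal G$ has a unique flat metric on the outer part for which the trivialization has length $1$ on the boundary. Its connection form along the boundary identifies $\mathcal G/K$ with the vector space of real one-forms of total integral zero. So the extensions modulo $K$ form an affine bundle. An equivariant section of this bundle defines $\ex$.

Property (1) is clear. For (2), join the chosen extension linearly to the tautological one. For (3), after the first step the two fields are the same Higgs bundle in two frames. Interpolate their boundary metrics and factor.
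\end{proof}

\subsection{The comparison}\label{sec:constants}
We fix constants in the following order.
\begin{itemize}
\item Let $b_1$ be the bound for $\iota$, and let $\rho_1=1^\flat$ be the radius given by Proposition \ref{stokes} for $\rho=1$.
\item All loops below lie on $|z|=\rho_1$ and have speed at most $n(b_1+1)$. Let $b_2>b_1$ bound their fillings on $\D_{\rho_1/2}$. We use $\ex$ for $(\rho_1/2,b_2)$.
\item Let $b_3$ be the bound in Lemma \ref{extend}(3). Put $\rho_2=(\rho_1/4)^\flat$ and $z_j=z_j(\rho_2)$.
\item Choose a small $\ga\le\ga(\rho_2)/4$, and then a small $z_*$ with all $|h_i(z_*)|\le\ga$.
\end{itemize}
Let $\st$ be the map of Proposition \ref{stokes} for $(1,b_1)$, and $\st'$ the one for $(\rho_1/4,b_3)$, both with $\rho'=\rho_2$. Put $S=\st\circ\,\iota$.

\begin{lemma}\label{test}
There is $\ep_1>0$ such that the following holds for standard $(\al,\hbar)$ with $\hbar$ small. Let $\vp:Z\to\cU(\rho_1/2,b_2,\ep_1)$ and $x:Z\to X$ be continuous and equivariant for a subtorus of $T_c$, and let $\vp$ have eigenvalues $\al$. Suppose that $\size(x)\le e^{2\ga/\hbar}$ and $d(\Psi(z_j),u_x(z_j))\le3\ga$ for all $j$. Then $S\circ\ex\circ\,\vp$ is equivariantly homotopic to $x$.
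\end{lemma}
\begin{proof}
We have $\st\iota\ex\vp\simeq\st'\iota\ex\vp\simeq\st'\vp\simeq x$. The outer homotopies come from Lemma \ref{unique}, and the middle one from Lemma \ref{extend}(3). All are defined when $\ep_1$ is small.
\end{proof}

\begin{prop}\label{compare}
Take $\ga$, then $\ep$, then $\al$, and then $\hbar$ sufficiently small, with $(\al,\hbar)$ standard.
\begin{enumerate}
\item The map $S:N_{\al,\ep}\to X$ induces an isomorphism on cohomology.
\item The induced isomorphism on $\bH^*_{T_c}$ identifies the action of each $w\in S_n$ with transport along a path from $t_0$ to $w(t_0)$ in $T^{\mathrm{reg}}$.
\item There is a $\bar T$-equivariant algebraic $(\C^*)^\kappa$-bundle $X^\sharp\to X$, defined over a number field, such that $S$ lifts to a $\bar T_c\times K$-equivariant map $S^\sharp:M^\square_{\al,\ep}\to X^\sharp$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Put $S'(x)=\ex\fl(u_x)$. For large $L$, the set $X_L=\{\size\le L\}$ is a deformation retract of $X$. Fix such an $L$. By Lemma \ref{rigid}, as $\al,\hbar\to0$ the filling of $u_x$ approaches $u_x$ and its characteristic polynomial approaches $f$, uniformly for $x\in X_L$. Normalizing the filling moves it by at most $\ga+o(1)$. So $S'$ maps $X_L$ into $N_{\al,\ep}$, and $SS'$ is homotopic to the inclusion by Lemma \ref{test}. Hence $S^*$ is injective.

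For surjectivity, fix in advance a radius $\ep_0$ to which Lemma \ref{slice} applies. Given a point of $N_{\al,\ep}$, with solution $\Psi$ and image $x$ under $S$, interpolate geodesically between the loops $\Psi$ and $u_x$. The speeds stay bounded, by nonpositive curvature. When $\ga,\ep,\al,\hbar$ are small, the fillings of all these loops have characteristic polynomials as close to $f$ as we wish. Otherwise a sequence with these four parameters tending to $0$ would contradict Lemma \ref{rigid} for $\lim u_x$. The same holds for the filling of any $u_x$ with $\size(x)\le e^{\ga/\hbar}$.

With Lemma \ref{extend}(2), this shows that the inclusion $N_{\al,\ep}\subset N_{\al,\ep_0}$ is homotopic to $S'S$, which factors through $X_{e^{\ga/\hbar}}$. The corresponding inclusion for $M$ is a cohomology isomorphism by Lemma \ref{slice}. So is the one for $N$, as one sees through the torus bundles $M\leftarrow M^\square\to N$. Hence $S^*$ is surjective.

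(2) The polygonal path with vertices $\al$, $\al+i\hbar\tau$, $w(\al)+i\hbar\tau$, $w(\al)$ is admissible and stays close to $0$. The map $S$ is defined continuously over this path and commutes with $w$.

(3) Choose unitary connections on the line bundles $\cF|_{O_a}$, continuously on $M^\square$, invariantly under $\bar T_c$ and compatibly with twisting by $K$. Parallel transport along the $\kappa$ arcs identifies $M^\square\to N$ with the product of the circle bundles of the lines $\cF_p\otimes\cF_{p'}^{-1}$, where $p,p'$ are the ends of an arc.

Choose a piece, from $z'$ to $z''$, of a path in $\Sigma_0$ as in Lemma \ref{sectors}(2), with $\rho_2\le|z'|<|z''|\le\rho_1$. Move the ends of the arcs inside $C_a$ to points over $z'$. The lines $\cF_p$ become eigenlines of $\vp(z')$.

As $\ga,\ep,\al,\hbar\to0$, the line $\bigwedge^kF_0^k$ grows from $z'$ to $z''$ at the least possible rate, because $\Psi$ is within $\ga$ of $u_x$. Apply Lemma \ref{growth} with $\mu$ just above the smallest real part. It shows that the flag $\Psi(z')F_0$ is uniformly close to the flag of eigenspaces of $\vp(z')$, ordered by the $h_i$. Orthogonal projection therefore identifies these eigenlines equivariantly with the lines $F_0^k/F_0^{k-1}$. Let $X^\sharp$ be the product of the $\C^*$-bundles of the corresponding ratios of these lines.
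\end{proof}

It follows that $S^\sharp$ induces an isomorphism of rings
\begin{equation}\label{iso}
H^*_{\bar T}(X^\sharp)\cong H^*(M_{\al,\ep}),
\end{equation}
and likewise for $\bH_\bT^*$. We use these to transport weights to $M_{\al,\ep}$. Apply \eqref{free} to the free actions of $K$ and $\bar T_c$ on $M^\square$, splitting off the center of $T_c$ by the determinant. With \eqref{kappa} this gives
\begin{equation}\label{shift}
\bH^{k}_{T_c}(X)\otimes\sgn\ \cong\ \bH_\bT^{k+2g-r}(M_{\al,\ep})(2g-r),
\end{equation}
compatibly with weights and with $S_n$. The sign representation is $\bigwedge^{n-1}\Lie\bar T_c$.

\section{The Frobenius and the perverse filtration}\label{sec:frob}

\subsection{}
Let $\cX$ be a smooth variety over a number field, with a compactification whose boundary is a simple normal crossings divisor $\bigcup_{i=1}^bD_i$. Enlarge the field so that all components are defined over it. Let $\mathrm{Fr}$ be a geometric Frobenius element at a prime of good reduction, of norm $q$ prime to $\ell$. Its eigenvalues on $\gr^W_k$ of $\ell$-adic cohomology have absolute value $q^{k/2}$ \cite{Del}. Let $s_i$ be the canonical section of $\cO(D_i)$, with any smooth metric.

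\begin{lemma}\label{galois}
There is a continuous map $\Log:\cX(\C)\to\R^b_{\ge0}$, with coordinates $-\log|s_i|+O(1)$, such that $\mathrm{Fr}$ acts on $R\Log_*\Q_\ell$. This action respects products and induces the usual action on $H^*(\cX,\Q_\ell)$.
\end{lemma}
\begin{proof}
The real oriented blow-up along the $D_i$ is a compact manifold with corners, with interior $\cX(\C)$. Choose compatible collars of its faces, with coordinates in $[0,1)$, extended by $1$ outside the collars. Let $\Log$ be minus the logarithm of these coordinates.

By the product structure, $R\Log_*\Q_\ell$ is constructible for the faces of the orthant. So it is determined by the diagram of its sections over the open stars of the faces. The preimage of the star of the face $I$ is homotopy equivalent to the part of the blow-up over $D_I=\bigcap_{i\in I}D_i$. The diagram is thus $I\mapsto R\Gamma(D_I,Rj_*\Q_\ell)$ with its restriction maps, where $j$ is the open inclusion of $\cX$. By Artin's comparison theorem it can be computed in the \'etale topology, where the Galois group acts on it compatibly with products.
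\end{proof}

Let $\si$ and $\si'$ be tuples of sections of one line bundle on $\cX$, each without common zeros. We call $\log(|\si|/|\si'|)$ a \emph{height function}. Given finitely many height functions, we can choose the compactification so that the fractional ideals generated by the tuples are invertible. Each height function is then a linear function of $\Log$, up to a bounded error.

\subsection{}
We fix the constants as in Proposition \ref{compare}, so that its conclusions also hold with $2\ep$ in place of $\ep$. We take $\ep$ and $\al$ so small that the polynomials in $\{\al\}\times B_{2\ep}$ are within $\ep_1/2$ of $f$. From now on $\al$ is fixed, and only $\hbar$ will be decreased.

\begin{prop}\label{endo}
For a suitable standard $\hbar$, there is an endomorphism $\Phi$ of the restriction of $R\pi_*\Q_\ell$ to $\{\al\}\times B_\ep$ which is a ring homomorphism on the cohomology of each fiber, and which acts on global cohomology as the Frobenius of $H^*_{\bar T}(X^\sharp)$ under \eqref{iso}.
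\end{prop}
\begin{proof}
\emph{An algebraic variety of norms.} Let $\Pi$ be a subset of the universal cover of $0<|z|\le\rho_1$ consisting of finitely many orbits of the deck group. We assume that it contains $z_*$, the $z_j$ and some points of the circle $|z|=\rho_1$. Identify $\bar T$ with the subgroup of $T$ whose first entry is $1$. Let $\mathrm{Inj}$ be the variety of injective maps $\C^n\to\C^{n'}$, with $n'$ large.

Let $\cX$ be the quotient by $\bar T$ of the variety of tuples $(x^\sharp,(g_z)_{z\in\Pi})$, where $x^\sharp\in X^\sharp$ and the $g_z\in\mathrm{Inj}$ have monodromy $t_0$. As $\mathrm{Inj}$ is a principal $\bar T$-bundle, $\cX$ is a smooth variety. It has an algebraic map $p:\cX\to[X^\sharp/\bar T]$.

The tuples in which the columns of $g_{z_*}$ have equal length form a $\bar T_c$-bundle $\cX^\square\to\cX(\C)$. For such a tuple we divide all $g_z$ by this length and regard them as norms. We write $x$ for the image of $x^\sharp$ in $X$. Consider the quantities
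\begin{equation}\label{data}
\de_k(g_z,g_{z'}),\qquad d(g_z,z^{\al/\hbar}),\qquad d(g_{z_j},u_x(z_j)),\qquad\hbar\log\size(x),
\end{equation}
where $z,z'\in\Pi$ are at most one turn apart. There are finitely many of them.

Up to $O(\hbar)$, each is a maximum of terms of the form $\mathrm{const}+\hbar\cdot(\text{height function})$. Indeed, by Cramer's rule, the operator norm of the identity between two norms given by injective matrices is comparable to a ratio of lengths of tuples of minors. The same holds on exterior powers, and on the subspaces and quotients defined by the flags or the coordinate axes. The norm $u_x(z_j)$ is comparable to the maximum of the quotient norms for $F_j$, weighted by the $e^{h_i(z_j)/\hbar}$. Finally, in $\bar T$-invariant terms the standard norm is given by the block diagonal matrix formed from the columns of $g_{z_*}$.

So for a suitable compactification, the quantities \eqref{data} are fixed Lipschitz functions of $\hbar\Log$, up to $O(\hbar)$.

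For large $n'$ there is a $\bar T_c$-equivariant map $e$ from $M^\square_{\al,2\ep}$ to the isometric embeddings in $\mathrm{Inj}$. Let $\Psi$ be the normalized solution for the field given by $\iota$. The formulas $x^\sharp=S^\sharp$ and $g_z=e\cdot(\Psi(z)^*\Psi(z))^{1/2}$ define a map
\[
\omega:M_{\al,2\ep}\to\cX(\C),\qquad p\circ\omega=S^\sharp .
\]

\emph{Tubes.} Triangulate $B_{2\ep}$ finely, so that $B_\ep$ is a full subcomplex and $R\pi_*\Q_\ell$ is constructible. For a vertex $v\in B_\ep$, let $U'_v$ be its open star. Let $U_v$ be the subset where the barycentric coordinate of $v$ exceeds a small constant. The $U_v$ cover $B_\ep$. For a simplex $\si$ of $B_\ep$, let $U_\si\subset U'_\si$ be the intersections over its vertices. The cohomology of $R\pi_*\Q_\ell$ on either set is its stalk along $\si$.

For $\eta>0$, let $Z_v\subset\cX(\C)$ be the open set where $\hbar\Log$ is at distance less than $\eta$ from $\hbar\Log(\omega(\pi^{-1}U_v))$. Put $Z=\bigcup Z_v$ and $Z_\si=\bigcap_{v\in\si}Z_v$. Each point of $Z_v$ has a \emph{partner} in $\pi^{-1}U_v$ for which the quantities \eqref{data} are the same up to $O(\eta+\hbar)$.

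We take $\eta$ and $\hbar$ so small that this error is less than the angular spacing of $\Pi$ on the circle $|z|=\rho_1$. Joining consecutive norms $g_z$ on that circle by geodesics gives a loop of speed at most $b_1+1$. Its filling is a field $\vp$, which depends continuously and equivariantly on the point of $Z^\square$.

We claim that $\Pi,\eta,\hbar$ can be chosen so that $(\vp,x)$ satisfies the hypotheses of Lemma \ref{test} on $Z^\square$, and $\pi(\ex\vp)\in U'_v$ on $Z^\square_v$.

If not, take an increasing sequence of sets $\Pi$ whose union is dense in the region and in its boundary circle. Let $\hbar$ and the errors tend to $0$, and pick a counterexample at each stage, with $v$ fixed. The polynomials of the partners tend to some $a\in\overline U_v\subset U'_v$. By Lemma \ref{type}(1) and \eqref{bounded}, the limit of their solutions satisfies \eqref{wkb} and is at bounded distance from $\lim z^{\al/\hbar}$.

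The norms $u(z)=\lim g_z$ have the same quantities \eqref{data} as this limit. So $u$ extends to a continuous family with the same two properties, and it is of type $a$ by Lemma \ref{type}(2). Lemma \ref{rigid} gives $\chi(\vp)\to a$, and hence $\pi(\ex\vp)\to a$. It also shows that the fillings converge to $u$, which is already normalized at $z_*$. The last two quantities in \eqref{data} are at most $\ga$ for the partners. So the hypotheses of Lemma \ref{test} hold along the ultrafilter, a contradiction.

\emph{The endomorphism.} Lemma \ref{test} now gives a homotopy $S\circ\ex\vp\simeq x$ on $Z^\square$. The $K$-bundle $M^\square\to N$ is the pullback under $S$ of the compact form of $X^\sharp\to X$. Lifting the homotopy, starting from $x^\sharp$, we obtain a lift of $\ex\vp$ to $M^\square$. It descends to a map
\[
\psi:Z\to M_{\al,2\ep},\qquad S^\sharp\circ\psi\simeq p,\qquad\psi(Z_\si)\subset\pi^{-1}U'_\si .
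\]
The $Z_\si$ are preimages of open sets under $\Log$. So Lemma \ref{galois} gives a morphism
\[
R\Gamma(\pi^{-1}U'_\si)\xrightarrow{\ \psi^*\ }R\Gamma(Z_\si)\xrightarrow{\ \mathrm{Fr}\ }R\Gamma(Z_\si)\xrightarrow{\ \omega^*\ }R\Gamma(\pi^{-1}U_\si)
\]
in the derived category of diagrams indexed by the simplices of $B_\ep$. Both ends are the diagram of $R\pi_*\Q_\ell$, so this defines an endomorphism $\Phi$ of that complex \cite[\S8.1]{KS}. Each of the three maps is multiplicative on cohomology. On global cohomology,
\[
\Phi\,(S^\sharp)^*=\omega^*\,\mathrm{Fr}\,\psi^*(S^\sharp)^*=\omega^*\,\mathrm{Fr}\,p^*=\omega^*p^*\,\mathrm{Fr}=(S^\sharp)^*\,\mathrm{Fr},
\]
because $p$ is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PW}]
By Lemma \ref{slice}, the cohomology ring of $\pi^{-1}(0)$ with its perverse filtration is that of $M_{\al,\ep}$. We may compute it over the open ball. Fix an isomorphism $\overline\Q_\ell\cong\C$.

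Let $\Phi_1$ be the action of $\Phi$ on the local system $\cL$. By multiplicativity, $\Phi$ acts on $\bigwedge^i\cL$, and hence on the perverse cohomology sheaf $I_i$, by $\bigwedge^i\Phi_1$. So every Frobenius eigenvalue on $\gr^P_i$ is an eigenvalue of $\bigwedge^i\Phi_1$. It remains to show that all $2g$ eigenvalues of $\Phi_1$ have absolute value $q$.

Let $\la$ be one of them, and let $\cL_\la\subset\cL$ be its generalized eigenspace, of rank $k$. The singular points of the curves in our slice lie over $z\ne0$. At such a point we can vary the value of $a$, its first derivatives and its mixed second derivative independently. So a general point of the discriminant corresponds to a nodal curve, and the monodromy around it is unipotent.

These loops generate the fundamental group of the complement of the discriminant in the ball. Therefore $\det\cL_\la$ is a constant summand of $\bigwedge^k\cL$. It gives a nonzero class in $\gr^P_kH^k(M_{\al,\ep})$ with eigenvalue $\la^k$. The weights on $H^k_{\bar T}(X^\sharp)$ are at most $2k$, so $|\la|\le q$.

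On the other hand $\HHH^{0,0,0}(\be)=\Q$, because $\HH^0(R_\Bj)$ vanishes in degree $0$ for every nonempty word $\Bj$. By Proposition \ref{KR}, $H^*_{T,c}(X)$ has a nonzero part of weight $0$. By duality and \eqref{shift}, $\bH^*_\bT(M_{\al,\ep})$ has a nonzero part of weight $4g$. By \eqref{borel}, some weight on $H^*(M_{\al,\ep})$ is then at least $4g$. So an eigenvalue of some $\bigwedge^i\Phi_1$ has absolute value at least $q^{2g}$. This forces $|\la|=q$ for every $\la$.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take cohomology over $\{\al\}\times B_\ep$, and write $\bH^*=\bH_\bT^*(M_{\al,\ep})=H^*(\cE)$. The filtered map $\cE^{\ge l}\to\cE$ induces a map of spectral sequences, whose target is \eqref{borel}. On the first page it is the inclusion of
\[
\bigoplus_kP_{2g-l+k}H^*(M_{\al,\ep})\otimes\Sym^k(\Lie\bT)[2k](k).
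\]
By Theorem \ref{PW}, this is exactly the subspace $W_{4g-2l}$. The target is a spectral sequence of mixed Hodge structures, and $W_{4g-2l}$ is an exact functor. So on every page the map is an isomorphism onto $W_{4g-2l}$.

It follows that $H^*(\cE^{\ge l})$ injects into $\bH^*$. Its image and $W_{4g-2l}\bH^*$ have the same associated graded for the filtration by $k$. That filtration and the image are stable under $S_n$ by construction, and $W$ is stable by Proposition \ref{compare}(2). The two subspaces are therefore isomorphic representations. All weights are even, so
\[
H^*(\cE^l)\cong\gr^W_{4g-2l}\bH^* .
\]
Combine this with Lemma \ref{slice}, Proposition \ref{koszul}, equation \eqref{shift} and duality. We obtain isomorphisms of $S_n$-representations
\begin{align*}
H^j(\cH_l)_0&\cong H^{2g+j-2l}(\cE^l)\cong\gr^W_{4g-2l}\bH^{2g+j-2l}\\
&\cong\gr^W_{2r-2l}\bH_{T_c}^{r+j-2l}(X)\otimes\sgn\cong\big(\gr^W_{2l}H^{r+2l-j}_{T,c}(X)\big)^*\otimes\sgn .
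\end{align*}
Replace $j$ by $j+m(m-1)$ and take the multiplicity space of $\bigwedge^mV$. By Lemma \ref{nested}, the left side becomes $H^j(C^{[l,l+m]})$. By Proposition \ref{KR}, the right side becomes the dual of $\HHH^{m,\,j+m(m-1),\,l-m}(\be)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{purity}]
The first claim follows because HOMFLYPT homology and the Milnor number are invariants of the link. By Theorem \ref{main}, the formula of \cite{ORS} holds exactly when each $C^{[l,l+m]}$ satisfies
\[
\sum_{j,k}(-1)^{j+k}t^k\dim\gr^W_kH^j=\sum_jt^j\dim H^j .
\]
Purity implies this identity. Conversely, setting $t=1$ shows that only terms with $k\equiv j$ modulo $2$ occur. The scheme is projective, so $k\le j$ in every term. Differentiating at $t=1$ then forces $k=j$.
\end{proof}

\end{document}
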